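# Fluctuations and the first correction to the Vlasov–Navier–Stokes equations for rigid disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ rigid disks with inertia in a planar Navier–Stokes flow, with no-slip boundary conditions and independent initial positions and velocities. In the scaling that leads to the Vlasov–Navier–Stokes equations, we determine the two orders beyond the mean field on any finite time interval. At order $N^{-1/2}$ the fluctuations are Gaussian. At order $N^{-1}$ the averaged dynamics solves the linearized equations with explicit sources: a Basset–Oseen history force, a collision term of Lenard–Balescu type, and a Reynolds stress. The microscopic model contains no noise or cut-off, and the data need be neither small nor monokinetic.

**Contents.** 1 Introduction · 2 Preliminaries · 3 The intermediate system · 4 Comparison with the disks · 5 Proof of the main Theorems · A Proof of Lemmas 2.1–2.3

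## 1 Introduction

The Vlasov–Navier–Stokes equations couple a spray to the surrounding fluid through a linear drag force. In applications this closure is often supplemented by a history force [MR83], by a diffusion in velocity due to hydrodynamic interactions [Koc90], and by a stress due to fluctuations of the fluid. These terms rest on formal arguments. Here we derive them, in two dimensions, from the equations for rigid bodies in a viscous fluid.

Let $B_i=B(X_i^N,R)$, $i=1,\dots,N$, be disks of mass $m=\frac1N+\pi R^2$ in a fluid of unit density and viscosity. We consider
$$
\left\{\begin{aligned}
\partial_tu_N+u_N\cdot\nabla u_N-\Delta u_N+\nabla p_N&=0,\quad \operatorname{div}u_N=0&&\text{in }\mathbb R^2\setminus\textstyle\bigcup_i\overline{B_i},\\
u_N&=V_i^N+\omega_i(x-X_i^N)^\perp&&\text{in }\overline{B_i},
\end{aligned}\right.\tag{1.1}
$$
together with Newton's laws
$$
\dot X_i^N=V_i^N,\qquad m\dot V_i^N=\frac gN+\int_{\partial B_i}\sigma n,\qquad \frac{mR^2}2\dot\omega_i=\int_{\partial B_i}(x-X_i^N)^\perp\cdot\sigma n.\tag{1.2}
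$$
Here $\sigma=2Du_N-p_N\,\mathrm{Id}$, $Du$ denotes the symmetric gradient, $n$ points out of $B_i$, and $g\in\mathbb R^2$ is gravity. The total drag is of order one when $|\log R|\sim N$. In that regime the mean-field description of $u_N$ and $f_N=\frac1N\sum_i\delta_{(X_i^N,V_i^N)}$ is
$$
\left\{\begin{aligned}
&\mathcal Tf:=\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((g+u-v)f\big)=0,\\
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=b:=\int(v-u)f\,dv,\qquad\operatorname{div}u=0.
\end{aligned}\right.\tag{1.3}
$$
See [HMMM20] for its Cauchy problem.

The friction term in (1.3) was obtained for prescribed obstacles in [All90, DGR08, CH20]. Very heavy bodies and negligible clouds of moving bodies are treated in [BFRZ24, BFRZ26]. System (1.3) has also been approached from kinetic mixtures [BDGR17, LX26], and from noisy particles with a mollified drag law [FLR21, GOPR26]. For spheres in a three-dimensional Stokes flow, Höfer and Schubert [HS23] derived the Vlasov–Stokes equations perturbatively, for vanishing inertia. Höfer, Mecherbet and Schubert [HMS25], whose work is our starting point, allow fixed inertia for monokinetic data and short times.

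These works concern the leading order. For fixed random obstacles, Gaussian fluctuations were established by Höfer and Jansen [HJ20]. For point particles with smooth pair forces, the central limit theorem is due to Braun and Hepp [BH77], and the correction of order $1/N$ was justified in [Due21, DSR21]. We know of no result of either kind for freely moving bodies in a fluid. Their interaction is singular, implicit and nonlocal in time, and each body also interacts with its own past.

### 1.1 Notation

We write $z=(x,v)$, $Z_i^N=(X_i^N,V_i^N)$, $\rho=\int f\,dv$ and $\|\cdot\|_q=\|\cdot\|_{L^q}$. We set $\|\cdot\|_*=\|\cdot\|_2+\|\cdot\|_\infty$ and $H^\infty=\bigcap_kH^k$. The Leray projection is $\mathbb P$, and $\Gamma(\tau,x)$ is the kernel of $e^{\tau\Delta}\mathbb P$.

The characteristic of (1.3) starting at $z$ is $\bar Z(t;z)=(\bar X,\bar V)$. Its drag and the flow it generates are
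$$
\bar F(t;z)=\bar V-u(t,\bar X),\qquad Y_z(t,x)=\int_0^t\Gamma\big(\tau,x-\bar X(t-\tau;z)\big)\bar F(t-\tau;z)\,d\tau .
$$

A *weak solution* of (1.1)–(1.2) on $[0,t_1]$ consists of $C^1$ curves $X_i^N$ and a divergence-free field $u_N\in C_w([0,t_1];L^2)\cap L^2(0,t_1;H^1)$. The closed disks stay disjoint, and $u_N$ is rigid on them as in (1.1). For every $t$ we require
$$
\Big[\frac12\|u_N\|_2^2+\frac1{2N}\sum_i\Big(|V_i^N|^2+\frac{R^2\omega_i^2}2\Big)\Big]_0^t+\int_0^t\|\nabla u_N\|_2^2\le\int_0^t\frac1N\sum_ig\cdot V_i^N\tag{1.4}
$$
and the usual momentum balance. We use the latter only for divergence-free $\varphi\in H^1((0,t)\times\mathbb R^2)$ that equal a constant $\varphi_i(t)$ on $B_i(t)$. It then reads
$$
\begin{aligned}
\Big[\int u_N\cdot\varphi+\frac1N\sum_iV_i^N\cdot\varphi_i\Big]_0^t={}&\int_0^t\!\!\int u_N\cdot\partial_t\varphi+(u_N\otimes u_N-\nabla u_N):\nabla\varphi\\
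&+\int_0^t\frac1N\sum_i\big(V_i^N\cdot\dot\varphi_i+g\cdot\varphi_i\big).
\end{aligned}\tag{1.5}
$$

We fix $T\ge1$. Implicit constants depend only on $f_0,u_0,g,T$, and $N$ is always large in terms of these.

### 1.2 Main results

We make the following assumptions.

- **(H1)** $R=e^{-4\pi N}$.
- **(H2)** The data $z_i=Z_i^N(0)$ are independent with density $f_0\in C_c^\infty(\mathbb R^4)$, and $u_0\in H^\infty(\mathbb R^2)$ is divergence free.
- **(H3)** $\|u_N(0)-u_0\|_2^2+R^2\max_i|\omega_i(0)|^2\le R$.

System (1.3) with data $(u_0,f_0)$ has a global smooth solution (Lemma 2.1). Its linearization, with a stress $\Sigma(t,x)$ and a flux $J(t,x,v)$ as sources, is
$$
\left\{\begin{aligned}
&\mathcal T\mathsf f+\operatorname{div}_v(\mathsf uf+J)=0,\qquad\operatorname{div}\mathsf u=0,\\
&\partial_t\mathsf u+\operatorname{div}(u\otimes\mathsf u+\mathsf u\otimes u+\Sigma)-\Delta\mathsf u+\nabla\mathsf p=\int(v-u)\mathsf f\,dv-\rho\mathsf u-\int J\,dv .
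\end{aligned}\right.\tag{1.6}
$$
For $z\in\operatorname{supp}f_0$, let $(\mathsf u_z,\mathsf f_z)$ solve (1.6) with $\Sigma=0$, $J=0$ and initial data $(0,\delta_z-f_0)$. This is the analogue of Rostoker's dressed test particle [Ros64]. By Lemma 2.2,
$$
\mathsf u_z=Y_z+\mathsf w_z,\qquad \mathsf f_z=\delta_{\bar Z(t;z)}-f+\mathsf q_z,\tag{1.7}
$$
where $\mathsf w_z$ is bounded and continuous and $\mathsf q_z(t)\in L^4$.

**Theorem 1.1 (Fluctuations).** *Assume (H1)–(H3). There are $C$, $N^*$ and sets $\Omega_N$ of configurations $(z_1,\dots,z_N)$, with $\mathbf P(\Omega_N)\ge1-CN^{-6/5}$, such that the following holds for $N\ge N^*$. For data in $\Omega_N$, every weak solution on an interval $[0,t_1]\subset[0,T]$ satisfies $\min_{i\ne j}|X_i^N-X_j^N|\ge N^{-4}$ and*
$$
\sup_{t\le t_1}\Big\|(u_N-u,\,f_N-f)-\frac1N\sum_{j}(\mathsf u_{z_j},\mathsf f_{z_j})\Big\|_{H^{-5}(\mathbb R^2)\times H^{-5}(\mathbb R^4)}\le CN^{-7/12}.\tag{1.8}
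$$
*Take any measurable choice of weak solutions on $[0,T]$ and condition on $\Omega_N$. Then $\sqrt N(u_N-u,f_N-f)(t)$ converges in law in $L^2(\mathbb R^2)\times H^{-5}(\mathbb R^4)$, jointly at finitely many times. The limit is the centred Gaussian field with the covariance of $(\mathsf u_z,\mathsf f_z)$, $z\sim f_0$.*

The field $Y_z$ is infinite at the particle that generates it. Its place is taken by the history term
$$
\mathcal B_z(t)=\frac{\log4t-\gamma_E}{8\pi}\bar F(t)+\int_0^t\Big[\Gamma\big(\tau,\bar X(t)-\bar X(t-\tau)\big)\bar F(t-\tau)-\frac{\bar F(t)}{8\pi\tau}\Big]d\tau,\tag{1.9}
$$
where $\gamma_E$ is Euler's constant. The integrand is $O(\tau^{-1/2})$, since $\Gamma(\tau,0)=(8\pi\tau)^{-1}\mathrm{Id}$. Define $S$ on the support of $f$ by
$$
S(t,\bar Z(t;z))=\mathcal B_z(t)+\mathsf w_z(t,\bar X(t;z)),
$$
and set
$$
J=Sf+\int\mathsf q_z\mathsf u_z\,f_0(z)\,dz,\qquad\Sigma=\int\mathsf u_z\otimes\mathsf u_z\,f_0(z)\,dz.\tag{1.10}
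$$

**Theorem 1.2 (First correction).** *In the setting of Theorem 1.1, let $(u^{(1)},f^{(1)})$ solve (1.6) with the sources (1.10) and zero initial data, in the sense of (2.7). For $t\le T$, divergence-free $\varphi\in H^\infty(\mathbb R^2)$ and $\psi\in C_c^\infty(\mathbb R^4)$,*
$$
\begin{aligned}
\mathbf E\Big[\int u_N(t)\cdot\varphi\,\Big|\,\Omega_N\Big]&=\Big\langle u(t)+\frac1Nu^{(1)}(t),\varphi\Big\rangle+o\Big(\frac1N\Big),\\
\mathbf E\big[\langle f_N(t),\psi\rangle\,\big|\,\Omega_N\big]&=\Big\langle f(t)+\frac1Nf^{(1)}(t),\psi\Big\rangle+o\Big(\frac1N\Big).
\end{aligned}
$$

**Remark 1.3.**

- In (1.10), $\mathcal B_z$ is the Basset–Oseen history force. The term $\mathsf w_z$ accounts for the response of the cloud and of the convection to one particle. By (A.1), $\int\mathsf q_z\mathsf u_zf_0$ is a diffusion flux in $v$ with memory, whose coefficient is the covariance of the fluid fluctuations. These last two terms are the friction and diffusion parts of a Lenard–Balescu operator. Finally, $\Sigma$ is a Reynolds stress.
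- The order $1/N$ is sharp. By (1.9) and (2.7), as $t\to0$,
$$\langle f^{(1)}(t),\psi\rangle=\frac{t\log t}{8\pi}\int(v-u_0)\cdot\nabla_v\psi\,f_0+O(t).$$
- Since $\mathbf P(\Omega_N^c)=o(1/N)$, the conditioning does not affect the expansion of bounded observables.
- (H3) holds if $u_0$ is modified inside the disks $B(X_i^N,2R)$ so as to match the particle velocities.
- Weak solutions exist up to the first contact. See [DE99, SST02] for bounded domains; the plane is obtained by exhaustion. The distance bound in Theorem 1.1 allows them to be continued up to $T$. We do not use uniqueness.
- The results are two-dimensional, and (H1) is the critical scaling there. In three dimensions, a formal count gives $O(1)$ true collisions in the whole system, which should add a Boltzmann term at order $1/N$. We prove nothing in that case.

### 1.3 Strategy

We first replace the disks by forces spread at the scale $\varepsilon=N^{-5}$, with a renormalized drag coefficient. A relative energy estimate shows that the error is $O(N^{-2})$, provided that no two particles come within $2\varepsilon$ of each other.

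As in [HMS25], the control of distances is the main obstacle. Here trajectories cross, so we argue differently. We show that changing the initial datum of one particle moves that particle by a comparable amount, and moves all the others much less. The relative position of two particles therefore has a bounded density on the relevant event, which makes close encounters unlikely. We also borrow the comparison with independent characteristics from [LP17], and the use of phase-space separation and time averaging of singular forces from [HJ07].

Testing with the dual of (1.6) then gives an identity with quadratic remainders, and Theorem 1.1 follows by bounding them. For Theorem 1.2 we compute their expectation. The delicate part is the correlation between a particle and the fluid very close to it. We control it by switching that particle off. The logarithmic divergence of its own field cancels the renormalization of the drag and leaves (1.9).

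Section 2 collects the tools. Sections 3 and 4 treat the intermediate system and its relation to the disks, and Section 5 proves the theorems.

## 2 Preliminaries

Throughout,
$$
\varepsilon=N^{-5},\quad\beta=N^{-4},\quad\mu=\frac{\log N}N,\quad\delta=\sqrt\mu,\quad\ell=N^{-12/25},\quad r_\tau=\sqrt\tau+\varepsilon .
$$
For $h>0$ and a field $w$ with $w(0)=0$, set
$$
w^>(t)=\mathbf 1_{t>h}\,e^{h\Delta}w(t-h),\qquad w^<=w-w^>.
$$
If $w=\int_0^te^{\tau\Delta}\mathbb P(\cdots)(t-\tau)\,d\tau$, these are the contributions of $\tau>h$ and $\tau<h$. For $h=T$ we have $w^<=w$.

### 2.1 Kernels and the corrector

Choose smooth radial functions $\eta_0,\eta_1$ supported in $\{\frac12<|x|<1\}$, with mass and second moment equal to $(1,0)$ and $(0,1)$ respectively. Put
$$
\eta(x)=\varepsilon^{-2}\big(\eta_0+R^2\varepsilon^{-2}\eta_1\big)(x/\varepsilon),\qquad K(\tau)=\Gamma(\tau)*\eta .
$$
Thus $\int\eta=1$ and $\int|x|^2\eta=R^2$. The first bound below is classical (see [KNSŠ09]):
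$$
|\nabla^k\Gamma(\tau,x)|\lesssim(|x|+\sqrt\tau)^{-2-k},\qquad|\nabla^kK(\tau,x)|\lesssim(|x|+r_\tau)^{-2-k},\qquad k\le2.\tag{2.1}
$$
The second follows from it if $|x|+\sqrt\tau\ge4\varepsilon$, and from Fourier inversion otherwise. Consequently
$$
|K(\tau,x)-K(\tau,y)|\lesssim|x-y|\big[(|x|+r_\tau)^{-3}+(|y|+r_\tau)^{-3}\big].\tag{2.2}
$$
We often use that, for a curve $X$ with bounded speed,
$$
|x-X(t-\tau)|+r_\tau\gtrsim|x-X(t)|+r_\tau .\tag{2.3}
$$

Define the drag coefficient $\kappa$ by
$$
\frac1\kappa=1+\frac{L_\varepsilon}N,\qquad L_\varepsilon=\frac1{4\pi}\int\log|y|\,\eta(y)\,dy .
$$
Then $|\kappa-1|\lesssim\mu$. Since $\eta$ is radial, $K(\tau,0)=\frac12(e^{\tau\Delta}\eta)(0)\,\mathrm{Id}$. The expansion $\int_0^h\tau^{-1}e^{-a^2/4\tau}d\tau=\log(4h/a^2)-\gamma_E+O(a^2/h)$ therefore gives
$$
\int_0^hK(\tau,0)\,d\tau+L_\varepsilon\mathrm{Id}=\frac{\log4h-\gamma_E}{8\pi}\mathrm{Id}+O(\varepsilon^2/h).\tag{2.4}
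$$

The steady Stokes flow generated by a unit force spread uniformly on $\partial B(0,a)$ is
$$
\Phi_a(x)=\frac1{4\pi}\Big[\Big(\frac12-\log\max(|x|,a)\Big)\mathrm{Id}+\Big(1-\frac{a^2}{|x|^2}\Big)_+\Big(\frac{x\otimes x}{|x|^2}-\frac{\mathrm{Id}}2\Big)\Big].
$$
In the spirit of [All90], we use the corrector $W=\Phi_R-\int\Phi_{|y|}\,\eta(y)\,dy$. It is Lipschitz and has divergence-free columns. It vanishes for $|x|\ge\varepsilon$ by the moment conditions on $\eta$, and it equals $(N/\kappa)\mathrm{Id}$ on $B(0,R)$ by (H1). Moreover, $|W|\lesssim1+\log(\varepsilon/\max(|x|,R))$ on its support.

Hence $\|W\|_\infty\lesssim N$ and $\|W\|_2\lesssim\varepsilon$. Each column has a stream function supported in $\overline{B(0,\varepsilon)}$ and bounded by $C\varepsilon$. For $e\in\mathbb R^2$ and divergence-free $\xi\in H^1$, we thus have
$$
\Big|\int We\cdot\xi\Big|\lesssim\varepsilon^2|e|\,\|\nabla\xi\|_2,\qquad\int\nabla(We):\nabla\xi=e\cdot\Big(\frac1{2\pi R}\int_{\partial B(0,R)}\xi-\int\eta\,\xi\Big).\tag{2.5}
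$$

### 2.2 The limit system and its linearization

The three lemmas below are proved in Appendix A.

**Lemma 2.1.** *System (1.3) has a unique solution with $u\in C^\infty([0,T];H^\infty)$ and $f\in C_c^\infty([0,T]\times\mathbb R^4)$.*

Fix $\theta\in C_c^\infty(\mathbb R^4)$ equal to one on the $1$-neighbourhood of $\bigcup_t\operatorname{supp}f(t)$. The dual of (1.6) is the backward problem
$$
\left\{\begin{aligned}
&\partial_t\psi+v\cdot\nabla_x\psi+(g+u-v)\cdot\nabla_v\psi+\theta\,(v-u)\cdot\varphi=0,\\
&\partial_t\varphi+\Delta\varphi+\mathbb P\Big[2(D\varphi)u+\int\chi f\,dv\Big]=0,\qquad\chi:=\nabla_v\psi-\varphi,
\end{aligned}\right.\tag{2.6}
$$
with data at a time $t_0\le T$ and $\operatorname{div}\varphi=0$.

We have $\int\chi f\,dv=-\int\psi\nabla_vf\,dv-\rho\varphi$, so both coupling terms are bounded operators on $H^k$. The uncoupled equations are a transport equation and a perturbed heat equation with smooth coefficients. Problem (2.6) is therefore well posed in $H^k(\mathbb R^2)\times H^k(\mathbb R^4)$ for every $k$, uniformly in $t_0$. For $k=5$, the bound controls $\varphi$ and $\chi$ in $W^{1,\infty}$.

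Testing (1.6) with $(\varphi,\psi)$ gives
$$
\big[\langle\mathsf u,\varphi\rangle+\langle\mathsf f,\psi\rangle\big]_0^{t_0}=\int_0^{t_0}\big(\langle\Sigma,\nabla\varphi\rangle+\langle J,\chi\rangle\big)\,dt.\tag{2.7}
$$
This identity determines the solution of (1.6), and we take it as the definition.

**Lemma 2.2.** *The solution $(\mathsf u_z,\mathsf f_z)$ has the form (1.7), with $\mathsf w_z$ continuous and $\operatorname{supp}\mathsf q_z\subset\operatorname{supp}f$. Uniformly in $t$ and $z$,*
$$
\|\mathsf u_z\|_{L^2\cap L^4}+\|\mathsf q_z\|_{L^2\cap L^4}+\|\mathsf w_z\|_\infty\lesssim1,\qquad\|\mathsf u_z^<\|_2\lesssim h^{1/2},\qquad\|\mathsf w_z^<\|_\infty\lesssim h^{1/4}.
$$
*Both $\mathsf u_z$ and $\mathsf f_z$ have mean zero under $f_0$.*

### 2.3 Typical configurations

Write $\bar Z_j=\bar Z(\cdot\,;z_j)$, $\bar F_j=\bar F(\cdot\,;z_j)$ and $\bar G_j=\eta*Y_{z_j}$. We split $u=\bar Q+\bar Y$, where
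$$
\bar Y=\int Y_zf_0(z)\,dz=\int_0^te^{\tau\Delta}\mathbb Pb(t-\tau)\,d\tau .
$$
Let $\mathcal G_N\subset(\operatorname{supp}f_0)^N$ be the compact, permutation-invariant set on which the following hold for all $t\le T$, $x\in\mathbb R^2$ and $N^{-1/5}\le h\le T$:

- **(G1)** $\#\{j:|\bar X_j(t)-x|<\ell\}\le C_1N\ell^2$.
- **(G2)** $\big\|\big(\frac1N\sum_j\bar G_j-\eta*\bar Y\big)^<(t)\big\|_*\le C_1\delta h^{1/2}$.
- **(G3)** $\min_{i\ne j}|z_i-z_j|\ge N^{-4/5}$.
- **(G4)** $\mathcal W_1(\frac1N\sum_j\delta_{z_j},f_0)\le N^{-1/5}$, where $\mathcal W_1$ is the Wasserstein distance.

**Lemma 2.3.** *If $C_1$ is large enough, then $\mathbf P(\mathcal G_N^c)\lesssim N^{-6/5}$.*

## 3 The intermediate system

For $\iota\in\{0,1\}$ consider
$$
\left\{\begin{aligned}
&\partial_tU+U\cdot\nabla U-\Delta U+\nabla P=\frac1N\sum_{j>\iota}F_j\,\eta(\cdot-X_j),\qquad\operatorname{div}U=0,\\
&\dot V_j=g-F_j,\qquad F_j=\kappa\big(V_j-U(X_j)\big),\\
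&U(0)=u_0,\qquad Z_j(0)=z_j,\qquad\text{where }Z_j=(X_j,V_j).
\end{aligned}\right.\tag{3.1}
$$
If $\iota=1$, particle 1 is passive. Unless stated otherwise, $\iota=0$. A solution is *exact* if $\dot X_j=V_j$, and *approximate* if the $X_j$ are $C^1$ curves with $|\dot X_j-V_j|\le\beta$.

Whether the curves are prescribed or given by $\dot X_j=V_j$, the usual fixed-point argument yields a unique local solution with $U\in C^1_tH^\infty_x$. It depends continuously on the data and persists as long as $\|U\|_\infty+\max_j|V_j|$ stays bounded.

We write $\vartheta=U-u$ and $U=Q+\frac1N\sum_{j>\iota}G_j$, with
$$
\begin{aligned}
G_j(t,x)&=\int_0^tK\big(\tau,x-X_j(t-\tau)\big)F_j(t-\tau)\,d\tau,\\
Q(t)&=e^{t\Delta}u_0-\int_0^te^{\tau\Delta}\mathbb P\operatorname{div}(U\otimes U)(t-\tau)\,d\tau .
\end{aligned}
$$
In this section all solutions are approximate solutions on some $[0,t_1]\subset[0,T]$, with data in $\mathcal G_N$ and either value of $\iota$.

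### 3.1 A priori bounds

**Proposition 3.1.** *For $N^{-1/5}\le h\le T$,*
$$
\|\vartheta\|_*+\max_j|Z_j-\bar Z_j|\lesssim\delta,\qquad\|\vartheta^<\|_*\lesssim\delta h^{1/2},\tag{3.2}
$$
$$
\|\nabla(Q-\bar Q)^<\|_\infty\lesssim\delta\log N,\qquad|U(t,x)-U(t,y)|\lesssim|x-y|+\ell^2\log N,\tag{3.3}
$$
$$
\|\nabla U\|_{L^\infty_{t,x}}+\|\partial_tU\|_{L^2_tL^\infty_x}\lesssim\varepsilon^{-1}.\tag{3.4}
$$
*In particular, exact solutions exist on $[0,T]$.*

**Proof.** **Step 1:** *Proof of (3.2).* Let $y=\|\vartheta\|_*+\max_j|Z_j-\bar Z_j|$, and work on the maximal interval on which $y\le\ell$. There $U$, $Z_j$, $\dot X_j$ and $F_j$ are bounded. By (G1) and a covering argument,
$$
\#\{j:|X_j(t)-x|\le r\}\lesssim N(r+\ell)^2.\tag{3.5}
$$
Summing over dyadic shells gives, for $0<r\lesssim1$,
$$
\frac1N\sum_j\frac1{(|x-X_j|+r)^2}\lesssim1+|\log r|+\frac{\ell^2}{r^2},\qquad\frac1N\sum_j\frac1{(|x-X_j|+r)^3}\lesssim\frac1r+\frac{\ell^2}{r^3}.\tag{3.6}
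$$
Both sums are $O(|x|^{-2})$ outside a fixed ball, so these bounds hold in $\|\cdot\|_*$. The same is true for the $\bar X_j$. Now split
$$
\vartheta=(Q-\bar Q)+\frac1N\sum_j(G_j-\bar G_j)+\Big(\frac1N\sum_j\bar G_j-\eta*\bar Y\Big)+(\eta*\bar Y-\bar Y)-\frac\iota NG_1 .
$$
The third term is controlled by (G2), and the last two are $O(\mu)$. The first has a Duhamel integrand bounded by $C\tau^{-1/2}y(t-\tau)$, because $\|\nabla\Gamma(\tau)\|_1\lesssim\tau^{-1/2}$.

For $\tau\le\ell^2$ we bound $G_j$ and $\bar G_j$ separately. By (3.6), this range contributes at most
$$
C\int_0^{\ell^2}\big(1+|\log r_\tau|+\ell^2r_\tau^{-2}\big)\,d\tau\lesssim\ell^2\log N.\tag{3.7}
$$
For $\tau\ge\ell^2$ we use $|F_j-\bar F_j|\lesssim y+\mu$, (2.2) and (3.6). They bound the integrand by $C\tau^{-1/2}(y(t-\tau)+\mu)$.

The particle equations give $|Z_j-\bar Z_j|(t)\lesssim\mu+\int_0^ty$. Altogether,
$$
y(t)\lesssim\delta+\int_0^t\tau^{-1/2}y(t-\tau)\,d\tau .
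$$
Hence $y\lesssim\delta\ll\ell$, and the interval is all of $[0,t_1]$. Restricting the same integrals to $\tau<h$ gives the second bound in (3.2), since $\ell^2\log N\ll\delta h^{1/2}$.

**Step 2:** *Spatial derivatives.* We have $\|\nabla G_j\|_\infty\lesssim\int_0^Tr_\tau^{-3}d\tau\lesssim\varepsilon^{-1}$. Hence
$$
\|\nabla U(t)\|_\infty\lesssim\varepsilon^{-1}+\int_0^t\tau^{-1/2}\|\nabla U(t-\tau)\|_\infty\,d\tau,
$$
and so $\|\nabla U\|_\infty\lesssim\varepsilon^{-1}$.

The Duhamel integrand of $\nabla(Q-\bar Q)$ is therefore bounded by $C\min(\delta\tau^{-1},\varepsilon^{-1}\tau^{-1/2})$. Splitting at $\tau=\varepsilon^4$ proves the first part of (3.3), and in particular $\|\nabla Q\|_\infty\lesssim1$. In $\frac1N\sum G_j$, the range $\tau\le\ell^2$ is bounded by (3.7), and the range $\tau\ge\ell^2$ has bounded gradient by (3.6). This gives the second part.

**Step 3:** *The time derivative.* Differentiate the formulas for $G_j$ and $Q$ at fixed $\tau$, and use $|\dot F_j|\lesssim\varepsilon^{-1}+\|\partial_tU\|_\infty$. With $k(\tau)=\tau^{-1/2}+\ell^2r_\tau^{-2}$, we obtain
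$$
\|\partial_tU(t)\|_\infty\lesssim r_t^{-2}+\varepsilon^{-1}+\int_0^tk(\tau)\|\partial_tU(t-\tau)\|_\infty\,d\tau .
$$
Here $\|r_t^{-2}\|_{L^2(0,T)}\lesssim\varepsilon^{-1}$ and $\int_0^Te^{-\lambda\tau}k\,d\tau\lesssim\lambda^{-1/2}+\ell^2\log N$. Young's inequality with the weight $e^{-\lambda t}$, for $\lambda$ large, proves (3.4). ∎

### 3.2 Encounters of two particles

Set $d_{ij}=|X_i-X_j|$, $\underline d_{ij}=\min_{[0,t_1]}d_{ij}$ and $\Lambda_{ij}=\int_0^{t_1}(d_{ij}+\varepsilon)^{-1}dt$.

**Lemma 3.2.** *For every $i$ and $r>0$,*
$$
\frac1N\sum_j(\underline d_{ij}+r)^{-2}\lesssim r^{-1}+\ell r^{-2},\tag{3.8}
$$
$$
\max_{j\ne i}\frac{\Lambda_{ij}}N\lesssim N^{-1/6},\qquad\frac1N\sum_{j\ne i,\ \underline d_{ij}<\ell}\Lambda_{ij}\lesssim N^{-1/30},\qquad\frac1N\sum_{j\ne i}\Lambda_{ij}\lesssim1.\tag{3.9}
$$

**Proof.** Apply (3.5) on a time grid of mesh $r+\ell$. This gives $\#\{j:\underline d_{ij}\le r\}\lesssim N(r+\ell)$, and (3.8) follows by dyadic summation.

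Let $X=X_i-X_j$, $V=V_i-V_j$ and $\pi_{ij}=|z_i-z_j|$. By (3.3),
$$
|\dot X-V|\le2\beta,\qquad|\dot V|\lesssim|X|+|V|+\ell^2\log N .
$$
By (G3), the additive errors are much smaller than $\pi_{ij}$. Gronwall's inequality, forward and backward in time, gives $|X|+|V|\sim\pi_{ij}$. It follows that $|\dot X|+|\dot V|\lesssim\pi_{ij}$.

We can thus divide $[0,t_1]$ into a bounded number of intervals, on each of which either $|X|\gtrsim\pi_{ij}$, or $\dot X\cdot e\gtrsim\pi_{ij}$ for a fixed unit vector $e$. In both cases integration gives
$$
\Lambda_{ij}\lesssim\pi_{ij}^{-1}\log N .
$$
With (G3), this proves the first bound in (3.9).

There are $O(N\ell)$ indices with $\underline d_{ij}<\ell$. Those with $\pi_{ij}\ge N^{-11/25}$ contribute $O(N^{-1/25}\log N)$ to the second sum. By (3.5) at $t=0$, only $O(N^{3/25})$ indices have smaller $\pi_{ij}$, and they contribute $O(N^{-2/25}\log N)$. The remaining indices in the third sum are handled by $\frac1N\sum_j(d_{ij}+\ell)^{-1}\lesssim1$, which follows from (3.5). ∎

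### 3.3 The influence of one particle

Let $p=40/19$. Then $\frac12-\frac1p=\frac1{40}$ and $\varepsilon^{2/p-1}=N^{1/4}$.

**Proposition 3.3.** *Let $(U,Z)$ be exact with $\iota=0$. Let $(\tilde U,\tilde Z)$ be a second solution, with parameter $\iota$ and with $\tilde z_j=z_j$ for $j\neq1$. Put $a=|z_1-\tilde z_1|$. Put $e=\iota\mu$ if the second solution is exact, and $e=\iota\mu+\beta$ otherwise. Then*
$$
\sup_t|Z_j-\tilde Z_j|+\int_0^{t_1}|F_j-\tilde F_j|\,dt\lesssim\begin{cases}e+a,&j=1,\\ e+N^{-1/6}a,&j\ne1.\end{cases}\tag{3.10}
$$
*If $e=0$, then also $|Z_1(t)-\tilde Z_1(t)|\gtrsim a$ for all $t$.*

**Proof.** **Step 1:** *Weighted norms.* For $\lambda\ge1$ let $[y]=\int_0^{t_1}e^{-\lambda t}|y|\,dt$. Define
$$
A_j=[F_j-\tilde F_j],\qquad A_0=[\,\|U-\tilde U\|_p],\qquad M_j=a\mathbf 1_{j=1}+e+A_j/\lambda .
$$
Let $A'$ and $M'$ be the maxima of $A_j$ and $M_j$ over $j\ge2$. Constants are independent of $\lambda$ until it is fixed in Step 4. Integrating the particle equations gives
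$$
|X_j-\tilde X_j|\lesssim e^{\lambda t}M_j,\qquad|\dot X_j-\dot{\tilde X}_j|\lesssim\lambda e^{\lambda t}M_j,\qquad[V_j-\tilde V_j]\le M_j .
$$

**Step 2:** *The fluid.* We have
$$
U-\tilde U=Q-\tilde Q+\frac1N\sum_j(G_j-\tilde G_j)+\frac\iota N\tilde G_1,
$$
and the last term is $O(\iota\mu)$ in $L^p\cap L^\infty$. Both $U$ and $\tilde U$ are bounded, and $\|\nabla\Gamma(\tau)\|_{p'}\lesssim\tau^{-1/2-1/p}$. Hence
$$
[\,\|Q-\tilde Q\|_p]\lesssim\lambda^{-1/2}A_0,\qquad[\,\|Q-\tilde Q\|_\infty]\lesssim\lambda^{-1/40}A_0 .
$$
In $G_j-\tilde G_j$, the difference of the forces contributes $O(A_j)$, because $\|K(\tau)\|_p\lesssim\tau^{-1+1/p}$.

For the difference of the positions we use (2.2). Interpolating between (3.6) and the $L^1$ bound $Cr_\tau^{-1}$ gives
$$
\Big\|\frac1N\sum_j(|\cdot-X_j|+r_\tau)^{-3}\Big\|_p\lesssim r_\tau^{-1}+\ell\,r_\tau^{-3+2/p},\qquad\int_0^Tr_\tau^{-3+2/p}d\tau\lesssim N^{1/4}.\tag{3.11}
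$$
The single term $j=1$ has norm $O(N^{-1}r_\tau^{-3+2/p})$. As $\ell N^{1/4}\le1$, we find for large $\lambda$
$$
A_0\lesssim A'+M'+N^{-3/4}(A_1+M_1).\tag{3.12}
$$

**Step 3:** *The forces.* Write $G_j(X_i)-\tilde G_j(\tilde X_i)=\mathrm I_{ij}+\mathrm{II}_{ij}$, where, with $s=t-\tau$,
$$
\begin{aligned}
\mathrm I_{ij}&=\int_0^tK\big(\tau,X_i(t)-X_j(s)\big)(F_j-\tilde F_j)(s)\,d\tau,\\
\mathrm{II}_{ij}&=\int_0^t\big[K\big(\tau,X_i(t)-X_j(s)\big)-K\big(\tau,\tilde X_i(t)-\tilde X_j(s)\big)\big]\tilde F_j(s)\,d\tau .
\end{aligned}
$$
Since $\|\nabla\tilde Q\|_\infty\lesssim1$,
$$
|F_i-\tilde F_i|\lesssim|Z_i-\tilde Z_i|+\|Q-\tilde Q\|_\infty+\iota\mu+\frac1N\sum_j\big(|\mathrm I_{ij}|+|\mathrm{II}_{ij}|\big).\tag{3.13}
$$
By (2.3) and Fubini's theorem, $\frac1N[\mathrm I_{ij}]\lesssim\alpha_{ij}A_j$, where
$$
\alpha_{ij}=\frac1N\int_0^T\frac{e^{-\lambda\tau}\,d\tau}{(\underline d_{ij}+r_\tau)^2}\lesssim\mu,\qquad\sum_j\alpha_{ij}\lesssim\lambda^{-1/2}+\ell\log N .
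$$
The last bound uses (3.8). For $j\ne i$, (2.2) and (2.3) give
$$
|\mathrm{II}_{ij}|\lesssim\int_0^t\big(|X_i-\tilde X_i|(t)+|X_j-\tilde X_j|(s)\big)\big[(d_{ij}(t)+r_\tau)^{-3}+(\tilde d_{ij}(t)+r_\tau)^{-3}\big]d\tau.\tag{3.14}
$$
Since $\int_0^T(d+r_\tau)^{-3}d\tau\lesssim(d+\varepsilon)^{-1}$, this implies $[\mathrm{II}_{ij}]\lesssim(M_i+M_j)(\Lambda_{ij}+\tilde\Lambda_{ij})$.

For $j=i$, the two arguments of $K$ differ by $O(\tau\lambda e^{\lambda t}M_i)$. As $\int_0^T\tau r_\tau^{-3}d\tau\lesssim1$, we get $[\mathrm{II}_{ii}]\lesssim\lambda M_i$.

**Step 4:** *Conclusion.* Insert these bounds, (3.9) and (3.12) in (3.13). For every $i$, and $N$ large in terms of $\lambda$,
$$
A_i\lesssim M_i+M'+\lambda^{-1/40}A'+N^{-1/6}(A_1+M_1).
$$
Fix $\lambda$ large. The indices $i\ge2$ give $A'\lesssim e+N^{-1/6}(A_1+a)$, and $i=1$ then gives $A_1\lesssim e+a$. This proves (3.10), and also $A_0\lesssim e+N^{-1/6}a$.

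Now let $e=0$. In (3.13) with $i=1$, keep the terms containing $(Z_1-\tilde Z_1)(t)$ and estimate all others as above. This yields
$$
\Big|\frac d{dt}(Z_1-\tilde Z_1)\Big|\lesssim L(t)|Z_1-\tilde Z_1|+y(t),\qquad\int y\,dt\lesssim N^{-1/6}a,
$$
where $L=1+\frac1N\sum_{j\ne1}\big[(d_{1j}+\varepsilon)^{-1}+(\tilde d_{1j}+\varepsilon)^{-1}\big]$. By (3.9), $\int L\,dt\lesssim1$. Gronwall's inequality backward in time gives $a\lesssim|Z_1(t)-\tilde Z_1(t)|+N^{-1/6}a$. ∎

**Corollary 3.4.** *Let both solutions be exact with the same data, and let particle 1 be passive in the second. For $h=(\log N)^{-50}$,*
$$
\int_0^T\|\vartheta^<-\tilde\vartheta^<\|_p+\Big|\vartheta^<(X_1)-\tilde\vartheta^<(\tilde X_1)-\frac1N\tilde G_1^<(\tilde X_1)\Big|\,dt\lesssim\mu h^{1/40}=o(1/N).
$$

**Proof.** Now $A_0$ and all $A_j,M_j$ are $O(\mu)$. We repeat Steps 2 and 3 with $\tau$ restricted to $(0,h)$. The terms of Step 2 gain the factors $h^{1/2}$, $h^{1/p}$ and $h^{1/2}+\ell N^{1/4}$, respectively. This bounds the first term.

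The expression in the second term equals
$$
(Q-\tilde Q)^<(X_1)+\big[(\tilde Q-\bar Q-\bar Y)^<\big]_{\tilde X_1}^{X_1}+\frac1N\sum_j\big(\mathrm I_{1j}^<+\mathrm{II}_{1j}^<\big).
$$
In $L^1(0,T)$, the first summand is $O(\mu h^{1/40})$. The second is $O(\mu(\delta\log N+h^{1/2}))$ by (3.3). The terms $\mathrm I$ sum to $O(\mu(h^{1/2}+\ell\log N))$ by (3.8).

In (3.14), indices with $\underline d_{1j}\ge\ell$ contribute $O(\mu h^{1/2})$, by (3.6) with $r=r_\tau+\ell$. The other indices $j\neq1$ contribute $O(\mu N^{-1/30})$ by (3.9). The same holds for $\tilde d_{1j}$. Finally, $j=1$ contributes $O(\mu/N)$. ∎

## 4 Comparison with the disks

Let $\Omega_N$ be the set of data in $\mathcal G_N$ whose exact solution satisfies $d_{ij}\ge N^{-7/2}$ on $[0,T]$ for all $i\ne j$. It is closed and invariant under permutations.

**Proposition 4.1.** *We have $\mathbf P(\Omega_N^c)\lesssim N^{-6/5}$. For data in $\Omega_N$, every weak solution on $[0,t_1]\subset[0,T]$ satisfies $|X_i^N-X_j^N|\ge N^{-4}$ for $i\ne j$. If $(U,Z)$ is the exact solution of (3.1), then*
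$$
\sup_{t\le t_1}\Big(\|u_N-U\|_2+\max_j|Z_j^N-Z_j|\Big)\lesssim N^{-2}.\tag{4.1}
$$

**Proof.** **Step 1:** *Probability of a close encounter.* Fix $t$, $j\ne1$ and $z_2,\dots,z_N$. On the corresponding section of $\mathcal G_N$, consider the map
$$
z_1\mapsto\big(X_1(t)-X_j(t),V_1(t)\big)\in\mathbb R^4 .
$$
By Proposition 3.3, it is injective and its inverse has a bounded Lipschitz constant. Since $V_1$ and $f_0$ are bounded, Fubini's theorem gives $\mathbf P(\mathcal G_N\cap\{d_{1j}(t)\le r\})\lesssim r^2$.

Take $r\sim N^{-7/2}$, and sum over all pairs and over a time grid of mesh $r$. This gives $\mathbf P(\mathcal G_N\setminus\Omega_N)\lesssim N^2r\lesssim N^{-3/2}$.

**Step 2:** *A test function.* Given a weak solution, solve (3.1) along the curves $\tilde X_j=X_j^N$, and call the result $(\tilde U,\tilde V,\tilde F)$. In Steps 2 and 3 we work on an interval on which
$$
\max_j|V_j^N-\tilde V_j|\le\beta,\qquad\min_{i\ne j}|X_i^N-X_j^N|\ge2\varepsilon.\tag{4.2}
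$$
There Proposition 3.1 applies. The function $\Upsilon(t)=\varepsilon^{-1}+\|\partial_t\tilde U(t)\|_\infty$ satisfies $\|\Upsilon\|_{L^2}\lesssim\varepsilon^{-1}$ and $|\dot{\tilde F}_j|\lesssim\Upsilon$.

Let $\Psi_j$ be the stream function of $\tilde U-\tilde U(\tilde X_j)$ that vanishes at $\tilde X_j$. Let $\theta_0\in C_c^\infty(B(0,2))$ equal one on $B(0,1)$. Set
$$
c=-\sum_j\nabla^\perp\Big(\theta_0\Big(\frac{\cdot-\tilde X_j}R\Big)\Psi_j\Big),\qquad\zeta=c+\frac1N\sum_jW(\cdot-\tilde X_j)\tilde F_j,\qquad u^a=\tilde U+\zeta .
$$
On $B_j$ we have $u^a=\tilde U(\tilde X_j)+\tilde F_j/\kappa=\tilde V_j$. Hence $u^a$ is admissible in (1.5).

Taylor's formula gives $|c|\lesssim R\varepsilon^{-1}$ and $|\nabla c|+|\partial_tc|\lesssim\Upsilon$. The support of $c$ has area $O(NR^2)$. Therefore
$$
\|u^a\|_\infty\lesssim1,\qquad\|\zeta\|_2\lesssim\varepsilon,\qquad\|\nabla c\|_2+\|\partial_tc\|_2\lesssim NR\,\Upsilon .
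$$

**Step 3:** *Relative energy.* Put $\xi=u_N-u^a$ and $\xi_j=V_j^N-\tilde V_j$, and let
$$
\mathcal E=\frac12\|\xi\|_2^2+\frac1{2N}\sum_j|\xi_j|^2 .
$$
The mean of $\xi$ over $\partial B_j$ is $\xi_j$. By (2.5), the terms containing $\eta$ cancel when (3.1) is tested with $\xi$, and we obtain
$$
\int(\partial_tu^a+\tilde U\cdot\nabla\tilde U)\cdot\xi+\nabla u^a:\nabla\xi+\frac1N\sum_j(\dot{\tilde V}_j-g)\cdot\xi_j=\int\partial_t\zeta\cdot\xi+\nabla c:\nabla\xi .
$$
Subtract (1.5) with $\varphi=u^a$ from (1.4), and add the change of $\frac12\|u^a\|_2^2+\frac1{2N}\sum_j|\tilde V_j|^2$. Using the last identity and (H3), we get
$$
\mathcal E(t)+\int_0^t\|\nabla\xi\|_2^2\le C\varepsilon^2+\int_0^t\!\!\int\big(u^a\otimes u_N-\tilde U\otimes\tilde U-\nabla c\big):\nabla\xi-\partial_t\zeta\cdot\xi .
$$
Here $\|u^a\otimes u_N-\tilde U\otimes\tilde U\|_2\lesssim\|\xi\|_2+\varepsilon$.

In $\partial_t\zeta$, we use the first bound in (2.5) when the derivative falls on $\tilde F_j$, and we integrate by parts when it falls on $\tilde X_j$. Thus
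$$
\Big|\int\partial_t\zeta\cdot\xi\Big|\lesssim(\varepsilon^2\Upsilon+\varepsilon)\|\nabla\xi\|_2+NR\,\Upsilon\|\xi\|_2 .
$$
Young's and Gronwall's inequalities give $\mathcal E\lesssim\varepsilon^2$. Consequently
$$
\|u_N-\tilde U\|_2\lesssim\varepsilon,\qquad\max_j|V_j^N-\tilde V_j|\lesssim\sqrt N\varepsilon\ll\beta .
$$

**Step 4:** *Closing the argument.* As long as (4.2) holds, Proposition 3.3 with $a=0$ gives $|Z_j-\tilde Z_j|\lesssim\beta$. Hence
$$
|X_i^N-X_j^N|\ge N^{-7/2}-C\beta\ge N^{-4}.
$$
Both inequalities in (4.2) hold strictly at $t=0$, and both have now been improved. By continuity and the continuation criterion for (3.1), they hold on $[0,t_1]$.

Finally, $F_j-\tilde F_j$ is bounded and is $O(\beta)$ in $L^1_t$. Therefore $\int_0^t\tau^{-1/2}|F_j-\tilde F_j|(t-\tau)\,d\tau\lesssim\beta^{1/2}$. We use this in Duhamel's formula, together with $\|K(\tau)\|_2\lesssim\tau^{-1/2}$ and $\|\nabla K(\tau)\|_2\lesssim r_\tau^{-2}$. Gronwall's inequality then gives $\|U-\tilde U\|_2\lesssim\beta^{1/2}=N^{-2}$. ∎

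## 5 Proof of the main Theorems

By Proposition 4.1, we may replace $(u_N,f_N)$ by $(U,\hat f_N)$. Here $(U,Z)$ is the exact solution of (3.1) and $\hat f_N=\frac1N\sum_j\delta_{Z_j}$. We write $\mathbf E'=\mathbf E[\mathbf 1_{\Omega_N}\,\cdot\,]$ and
$$
(\vartheta^{\rm lin},f^{\rm lin})=\frac1N\sum_j(\mathsf u_{z_j},\mathsf f_{z_j}).
$$
By Lemma 2.2 and independence,
$$
\mathbf E\|\vartheta^{\rm lin}\|_2^2+\mathbf E\|f^{\rm lin}\|_{H^{-5}}^2\lesssim\frac1N,\qquad\mathbf E\|(\vartheta^{\rm lin})^<\|_2^2\lesssim\frac hN.\tag{5.1}
$$

**Step 1:** *The duality identity.* Let $(\varphi,\psi)$ solve (2.6) on $[0,t_0]$, and set $I=\langle\vartheta,\varphi\rangle+\langle\hat f_N-f,\psi\rangle$. Write
$$
F_j=V_j-u(X_j)-E_j,\qquad E_j=\vartheta(X_j)+(1-\kappa)\big(V_j-U(X_j)\big).
$$
All particles lie where $\theta=1$. Subtracting (1.3) from (3.1) and using $\|\eta*\varphi-\varphi\|_\infty\lesssim\varepsilon\|\nabla\varphi\|_\infty$, we find
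$$
\dot I=\int\vartheta\cdot\big(\partial_t\varphi+\Delta\varphi+2(D\varphi)u\big)+\int\vartheta\otimes\vartheta:\nabla\varphi+\frac1N\sum_jE_j\cdot\chi(Z_j)+O(\varepsilon).
$$
By (2.6), the first term equals $-\langle f,\vartheta\cdot\chi\rangle$. By (2.7), $I(0)=\langle\vartheta^{\rm lin},\varphi\rangle(t_0)+\langle f^{\rm lin},\psi\rangle(t_0)$. Hence
$$
I(t_0)=I(0)+\int_0^{t_0}\big(\mathcal R_1+\mathcal R_2+\mathcal R_3+\mathcal R_4\big)\,dt+O(\varepsilon),\tag{5.2}
$$
where, for any $h$,
$$
\begin{aligned}
\mathcal R_1&=\int\vartheta\otimes\vartheta:\nabla\varphi,&\qquad\mathcal R_2&=\langle\hat f_N-f,\vartheta^>\cdot\chi\rangle,\\
\mathcal R_3&=\langle\hat f_N-f,\vartheta^<\cdot\chi\rangle,&\mathcal R_4&=\frac{\kappa L_\varepsilon}N\langle\hat f_N,(v-U)\cdot\chi\rangle .
\end{aligned}
$$

**Step 2:** *Proof of Theorem 1.1.* Take final data of norm one in $H^5\times H^5$, and let $h=N^{-1/5}$. By (3.2),
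$$
|\mathcal R_1|+|\mathcal R_4|\lesssim\mu,\qquad|\mathcal R_3|\lesssim\delta h^{1/2},\qquad\|\vartheta^>\|_{W^{1,\infty}}\lesssim\delta h^{-1/2}.
$$
The flow $\bar Z$ is Lipschitz, so (G4) and (3.2) give $\mathcal W_1(\hat f_N,f)\lesssim N^{-1/5}$. Thus $|\mathcal R_2|\lesssim\delta h^{-1/2}N^{-1/5}$. The total is $O(\delta N^{-1/10})$, and therefore
$$
\|\vartheta-\vartheta^{\rm lin}\|_{H^{-5}}+\|\hat f_N-f-f^{\rm lin}\|_{H^{-5}}\lesssim N^{-7/12}.\tag{5.3}
$$
This proves (1.8).

From now on, $h=(\log N)^{-50}$. The smoothing of $e^{h\Delta}$ and (5.3) give
$$
\|(\vartheta-\vartheta^{\rm lin})^>\|_{H^5}\lesssim h^{-5}N^{-7/12}.\tag{5.4}
$$
Combining this with (3.2) and (5.1), we obtain
$$
\sup_t\mathbf E'\|\vartheta-\vartheta^{\rm lin}\|_2^2=o(1/N).\tag{5.5}
$$
The central limit theorem in Hilbert spaces applies to the bounded independent variables $(\mathsf u_{z_j},\mathsf f_{z_j})$. Together with (5.3) and (5.5), it completes the proof of Theorem 1.1.

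In the remaining steps the final data of (2.6) are fixed and smooth, and constants may depend on them. We apply $N\mathbf E'$ to (5.2). Since $\mathbf EI(0)=0$ and $I(0)$ is bounded, $N\mathbf E'I(0)=O(N^{-1/5})$.

**Step 3:** *The Reynolds stress and the smooth part.* By independence, $N\mathbf E[\vartheta^{\rm lin}\otimes\vartheta^{\rm lin}]=\Sigma$. Thus (5.1) and (5.5) imply, uniformly in $t$,
$$
N\mathbf E'\mathcal R_1=\langle\Sigma,\nabla\varphi\rangle+o(1).\tag{5.6}
$$

In $\mathcal R_2$ we may multiply $\chi$ by $\theta$, and $\|\theta\chi\cdot w\|_{H^5(\mathbb R^4)}\lesssim\|w\|_{H^5(\mathbb R^2)}$. By (5.1), (5.3) and (5.4), replacing both factors by their linear approximations costs $O(h^{-5}N^{-13/12})$ in expectation. Removing $\mathbf 1_{\Omega_N}$ afterwards costs $O(h^{-5/2}N^{-6/5})$.

The summands of $\vartheta^{\rm lin}$ and $f^{\rm lin}$ are independent and centred, so only the diagonal terms survive:
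$$
N\mathbf E'\mathcal R_2=\int\langle\mathsf f_z,\mathsf u_z^>\cdot\chi\rangle f_0(z)\,dz+o(1).
$$
Insert (1.7). The term $-f$ drops out because $\mathsf u_z$ is centred. Lemma 2.2 then gives
$$
N\mathbf E'\mathcal R_2=\int\Big[(Y_z^>+\mathsf w_z)(\bar X)\cdot\chi(\bar Z)+\langle\mathsf q_z\mathsf u_z,\chi\rangle\Big]f_0(z)\,dz+o(1).\tag{5.7}
$$

**Step 4:** *The near field.* By symmetry,
$$
\mathbf E'\mathcal R_3=\mathbf E'\big[\vartheta^<(X_1)\cdot\chi(Z_1)-\langle f,\vartheta^<\cdot\chi\rangle\big].
$$
Let $(\tilde U,\tilde Z)$ be the exact solution with the same data in which particle 1 is passive. Proposition 3.3 gives $|Z_1-\tilde Z_1|\lesssim\mu$. By Corollary 3.4, up to an error $o(1/N)$ in $L^1(0,t_0)$,
$$
\mathbf E'\mathcal R_3=\frac1N\mathbf E'\big[\tilde G_1^<(\tilde X_1)\cdot\chi(\tilde Z_1)\big]+\mathbf E'\big[\tilde\vartheta^<(\tilde X_1)\cdot\chi(\tilde Z_1)-\langle f,\tilde\vartheta^<\cdot\chi\rangle\big].\tag{5.8}
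$$
We claim that the last expectation is $o(1/N)$.

The field $\tilde U$ does not depend on $z_1$. It is defined, and satisfies (3.2), whenever $(z_2,\dots,z_N)$ lies in the projection $\mathcal G'$ of $\mathcal G_N$. The path $\tilde Z_1$ is then defined for every $z_1$. We may replace $\Omega_N$ by the larger set $\operatorname{supp}f_0\times\mathcal G'$ at a cost $O(\delta N^{-6/5})$.

Integrating first in $z_1$ turns the bracket into $\langle\tilde f-f,\tilde\vartheta^<\cdot\chi\rangle$. Here $\tilde f$ is the image of $f_0$ under the flow $\tilde Z(t;z)$ of the vector field $(v,\,g-\kappa(v-\tilde U))$.

Since $u$ is Lipschitz and $\|\tilde\vartheta\|_\infty\lesssim\delta$, we have $|\tilde Z-\bar Z|\lesssim\delta$ on bounded sets. Moreover,
$$
\tilde f(t,\tilde Z(t;z))=e^{2\kappa t}f_0(z),\qquad f(t,\bar Z(t;z))=e^{2t}f_0(z).
$$
As $f$ is Lipschitz, $\|\tilde f-f\|_\infty\lesssim\delta$, and both densities are supported in a fixed ball. Hence
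$$
|\langle\tilde f-f,\tilde\vartheta^<\cdot\chi\rangle|\lesssim\delta^2h^{1/2}=o(1/N),
$$
which proves the claim.

**Step 5:** *The history force.* Let $t>h$. We have $\tilde X_1(t)-\tilde X_1(t-\tau)=O(\tau)$ and $\tilde F_1(t-\tau)=\bar F_1(t)+O(\delta+\tau)$. By (2.1),
$$
\tilde G_1^<(t,\tilde X_1(t))=\Big(\int_0^hK(\tau,0)\,d\tau\Big)\bar F_1(t)+O(h^{1/2}+\delta\log N).
$$
On the other hand, (3.2) and $|L_\varepsilon|\lesssim\log N$ give
$$
N\mathbf E'\mathcal R_4=L_\varepsilon\int\bar F\cdot\chi(\bar Z)\,f_0(z)\,dz+o(1).
$$
By (2.4), the divergences in $\varepsilon$ cancel. Up to an error $o(1)$ in $L^1(h,t_0)$,
$$
N\mathbf E'(\mathcal R_3+\mathcal R_4)=\frac{\log4h-\gamma_E}{8\pi}\int\bar F\cdot\chi(\bar Z)\,f_0(z)\,dz.\tag{5.9}
$$
The divergence in $h$ cancels against (5.7). Indeed, (1.9) shows that
$$
Y_z^>(t,\bar X(t))+\frac{\log4h-\gamma_E}{8\pi}\bar F(t)=\mathcal B_z(t)+O(h^{1/2}).
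$$
For $t\le h$, the self-term in (5.8) and $\mathcal R_4$ are $O(\mu)$, while $|\mathcal B_z(t)|\lesssim1+|\log t|$. These times are negligible because $h\log N\to0$.

**Step 6:** *Proof of Theorem 1.2.* Adding (5.6), (5.7) and (5.9) and recalling (1.10), we obtain
$$
N\mathbf E'I(t_0)\longrightarrow\int_0^{t_0}\big(\langle\Sigma,\nabla\varphi\rangle+\langle J,\chi\rangle\big)\,dt .
$$
By (2.7), the right-hand side equals $\langle u^{(1)},\varphi\rangle(t_0)+\langle f^{(1)},\psi\rangle(t_0)$. Divide by $\mathbf P(\Omega_N)\to1$ and take the final data $(\varphi,0)$ and $(0,\psi)$. ∎

## A Proof of Lemmas 2.1–2.3

**Proof of Lemma 2.1.** The standard $H^k$ energy estimates give a unique local smooth solution, which persists as long as $\|u\|_{W^{1,\infty}}$ is bounded. The energy identity bounds $\|u\|_2$ and $\int_0^t\mathcal D$, where $\mathcal D=\int|v-u|^2f$.

Let $P(t)$ be one plus the largest speed in the support of $f$ up to time $t$. From $f\le e^{2t}\|f_0\|_\infty$ we get $\rho\lesssim P^2$ and $\|b\|_2^2\lesssim P^2\mathcal D$. The enstrophy identity therefore gives
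$$
\|\nabla u(t)\|_2^2+\int_0^t\|\Delta u\|_2^2\lesssim P(t)^2 .
$$
By Agmon's inequality,
$$
P(t)\lesssim1+\int_0^t\|u\|_\infty\lesssim1+\int_0^t\|\Delta u\|_2^{1/2}\lesssim P(t)^{1/2}.
$$
Hence $P$ and $\|u\|_{H^1}$ are bounded, and so $b$ and $u\otimes u$ are bounded in $L^4$. Duhamel's formula and (2.1) then bound $\|u\|_\infty$, and thus $\|b\|_\infty$. They also give
$$
\|\nabla u(t)\|_\infty\lesssim1+\int_0^t\tau^{-1/2}\|\nabla u(t-\tau)\|_\infty\,d\tau,
$$
and Gronwall's inequality concludes the proof. ∎

**Proof of Lemma 2.2.** For a field $w$, the solution of $\mathcal T\mathsf q=-w\cdot\nabla_vf$ with zero initial data is given by
$$
\mathsf q[w](t,\bar Z(t;y))=-\int_0^te^{2(t-s)}(w\cdot\nabla_vf)(s,\bar Z(s;y))\,ds.\tag{A.1}
$$
It is supported in $\operatorname{supp}f$, and $\|\mathsf q[w](t)\|_q\lesssim\int_0^t\|w\|_q$ for $q=2,4$. With $\mathsf q_z=\mathsf q[\mathsf u_z]$, system (1.6) becomes $\mathsf u_z=Y_z-\bar Y+\mathcal L\mathsf u_z$, where
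$$
\mathcal Lw=\int_0^te^{\tau\Delta}\mathbb P\Big[\int(v-u)\mathsf q[w]\,dv-\rho w-\operatorname{div}(u\otimes w+w\otimes u)\Big](t-\tau)\,d\tau .
$$
We have
$$
\|\mathcal Lw(t)\|_q\lesssim\int_0^t\tau^{-1/2}\sup_{s\le t-\tau}\|w(s)\|_q\,d\tau,\qquad\|Y_z(t)\|_q\lesssim1 .
$$
The Neumann series therefore converges in $L^\infty_t(L^2\cap L^4)$, and the means vanish by linearity.

The Duhamel integrand of $\mathsf u_z$ is $O(\tau^{-1/2})$ in $L^2$. That of $\mathsf w_z=\mathcal L\mathsf u_z-\bar Y$ is $O(\tau^{-3/4})$ in the space of bounded continuous functions. This gives the remaining claims. ∎

**Proof of Lemma 2.3.** The points $\bar X_j(t)$ are independent, have bounded speed, and have a bounded density supported in a fixed ball. We apply Chernoff's inequality on a grid of mesh $\ell$ in $(t,x)$, to balls of radius $C\ell$. It shows that (G1) fails with probability at most $N^Ce^{-cN\ell^2}$.

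By (2.1) and (2.3),
$$
|\bar G_j^<(t,x)|\lesssim\log\big(1+h\,(|x-\bar X_j(t)|+\varepsilon)^{-2}\big).
$$
With $\langle x\rangle=1+|x|$, this gives $|\bar G_j^<|\lesssim\langle x\rangle^{-2}\log N$ and $\mathbf E|\bar G_j^<|^2\lesssim h\langle x\rangle^{-4}$. Since $\delta\log N\ll h^{1/2}$, Bernstein's inequality yields
$$
\mathbf P\Big(\Big|\frac1N\sum_j\bar G_j^<-\eta*\bar Y^<\Big|(t,x)>A\delta h^{1/2}\langle x\rangle^{-2}\Big)\le4N^{-cA^2}.
$$
The functions $\bar G_j^<$ are Lipschitz in $(t,h,x)$ with constant $O(\varepsilon^{-3})$. For $A$ large, a union bound over a grid of mesh $N^{-20}$ controls the region $|x|\le N$, outside an event of probability $O(N^{-2})$. On $|x|\ge N$, the bound $C|x|^{-2}$ contributes $O(1/N)$ to $\|\cdot\|_*$. This proves (G2).

Condition (G3) fails with probability $O(N^2N^{-16/5})=O(N^{-6/5})$. Finally, for a compactly supported law in $\mathbb R^4$, the expected $\mathcal W_1$-distance to the empirical measure is $O(N^{-1/4})$ [FG15]. By McDiarmid's inequality, (G4) fails with probability at most $e^{-cN^{3/5}}$. ∎
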